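\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\divi}{div}

\title[Cayley--Salmon hypersurfaces]{Cayley--Salmon hypersurfaces and\\ maximal finite subgroups of Cremona groups}
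\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{The ground field is $\CC$, except where another field is named.}

\begin{document}

\begin{abstract}
We prove that every non-trivial finite group $G$ occurs as a maximal algebraic subgroup
of the complex Cremona group of rank $n$, for every $n\geqslant 2|G|-2$.
\end{abstract}

\maketitle

The equation of a smooth cubic surface can be written as an equality between two products of three linear forms.
This is its Cayley--Salmon form \cite[Chapter~9]{Dolgachev}, and it makes sense in every dimension.
Fix $m\geqslant 3$, and let $\VV$ be the vector space of tuples $(a,b,x_1,\ldots,x_m,y_1,\ldots,y_m)$,
where $a$ and $b$ are constants, and $x_i$ and $y_j$ are linear forms in $m+1$ variables.
A general tuple defines a hypersurface $X\subset\PP^m$ by the equation
\begin{equation}
\label{equation:CS}
a\,x_1x_2\cdots x_m=b\,y_1y_2\cdots y_m.
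\end{equation}
We call $X$ \emph{a Cayley--Salmon hypersurface}.
It has dimension $m-1$, and $-K_X\sim H$, where $H$ is a hyperplane section.
For $m=4$, it is a quartic threefold with $36$ nodes.

The hypersurface $X$ contains $m^2$ prime divisors
$$
\Pi_{ij}=\{x_i=y_j=0\}\cong\PP^{m-2}.
$$
Let $\partial$ be their union, and set $X^\circ=X\setminus\partial$.
The functions $t_i=y_i/x_i$ give a morphism
\begin{equation}
\label{equation:torus}
X^\circ\longrightarrow\{b\,t_1\cdots t_m=a\}\cong\mathbb{G}_{\mathrm{m}}^{m-1}.
\end{equation}
It is birational, since the $m$ linear equations $y_i=t_ix_i$ determine a point of $\PP^m$ for general~$t$.
So $X$ is rational over any field that contains the coefficients of the tuple.
This construction requires a matching between the forms $x_i$ and the forms $y_j$.
Our first result implies that $X$ is far from being rational once the forms $y_j$ are permuted transitively.

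\begin{theorem}
\label{theorem:canonical}
Suppose that $m\geqslant 4$ and $X$ is general.
Then $X$ has terminal singularities, and the log pair $(X,\frac{1}{k}\cM)$ is canonical for every mobile linear system $\cM\subset|kH|$.
\end{theorem}

\begin{corollary}
\label{corollary:norm}
Let $\FF^\prime/\FF$ be an extension of degree $m\geqslant 4$ of fields of characteristic zero.
Let $x_1,\ldots,x_m$ be general linear forms over $\FF$, and let $y$ be a general linear form over $\FF^\prime$.
Then the geometrically rational hypersurface
$$
\big\{x_1\cdots x_m=\mathrm{N}_{\FF^\prime/\FF}(y)\big\}\subset\PP^m_{\FF}
$$
is birationally superrigid over $\FF$, and its only birational selfmap over $\FF$ is the identity.
\end{corollary}

This is an analogue, in every higher dimension, of the theorem of Segre and Manin on minimal cubic surfaces \cite{Manin}.
We will use Theorem~\ref{theorem:canonical} to study the Cremona group $\Bir(\PP^n)$.

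An algebraic subgroup of $\Bir(\PP^n)$ is \emph{maximal} if no other algebraic subgroup contains it; see \cite{BlancFurter} for the definitions.
Finite subgroups are algebraic, so one can ask which finite groups are maximal.
For $n=2$, the answer is contained in Blanc's classification \cite{Blanc}, see also~\cite{DolgachevIskovskikh}.
For instance, a general Bertini involution generates a maximal subgroup of $\Bir(\PP^2)$,
while an element of prime order $p\geqslant 7$ never does, because it is linearizable.
For $n=3$, the maximal \emph{connected} algebraic subgroups are classified \cite{Umemura,BFT},
and so are the non-abelian finite simple groups that embed in $\Bir(\PP^3)$ \cite{ProkhorovSimple}.
Finite maximal subgroups in higher rank can be obtained from equivariantly birationally superrigid rational Fano varieties.
For such varieties, see \cite{CheltsovShramov} and the recent paper \cite{CMS}, which treats three large groups acting on $\PP^4$, $\PP^5$ and $\PP^7$.
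To our knowledge, all earlier examples concern groups of a special kind.
Our main result shows that there is no restriction on the group at all.

\begin{theorem}
\label{theorem:main}
Let $G$ be a non-trivial finite group, and let $n\geqslant 2|G|-2$.
Then $\Bir(\PP^n)$ contains a maximal algebraic subgroup that is isomorphic to $G$ and coincides with its normalizer.
Such subgroups form uncountably many conjugacy classes.
\end{theorem}

\begin{corollary}
\label{corollary:centralizer}
Let $m\geqslant 2$ and $n\geqslant 2m-2$.
Then $\Bir(\PP^n)$ contains an element of order $m$ that commutes only with its own powers.
\end{corollary}

\begin{remark}
Some lower bound on $n$ is needed. For fixed $n$, the group $\Bir(\PP^n)$ is Jordan \cite{ProkhorovShramov,Birkar},
so it contains only finitely many non-abelian finite simple groups up to isomorphism.
\end{remark}

To prove Theorem~\ref{theorem:main}, we let $G$ act on a rational variety fibred into Cayley--Salmon hypersurfaces of degree $|G|$,
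in such a way that $G$ permutes the forms $y_j$.
Theorem~\ref{theorem:canonical} controls the generic fibre.
To control the base, we follow the principle of Sarkisov and Pukhlikov that a sufficiently twisted fibration is rigid \cite{Sarkisov,Pukhlikov}.
We measure the twisting by the CM line bundle, so we do not have to analyze degenerate fibres.

Let us start by spelling out the generality conditions.
For $P\in X^\circ$, let $e(P)$ be the largest dimension of a linear subspace of $X$ passing through $P$.
Choose affine coordinates centered at $P$, and scale the forms so that $x_i=1+\xi_i$ and $y_j=1+\eta_j$,
where $\xi_i$ and $\eta_j$ are homogeneous linear functions. Then $X$ is given by
\begin{equation}
\label{equation:Taylor}
q_1+q_2+\cdots+q_m=0,
\end{equation}
where $q_l$ is the difference of the $l$-th elementary symmetric polynomials in $\xi$ and in $\eta$.

\begin{lemma}
\label{lemma:general}
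A general Cayley--Salmon hypersurface has the following properties.
\begin{enumerate}
\item Any $m+1$ of the forms $x_i$, $y_j$ are linearly independent, and $X^\circ$ is smooth.
\item The set of points $P\in X^\circ$ with $e(P)\geqslant e$ has codimension at least $e^2$.
In particular, one has $e(P)(e(P)+1)\leqslant m-1$ for all $P\in X^\circ$.
\item If $e=e(P)\geqslant 2$, then $q_1,\ldots,q_e$ is a regular sequence.
\item Suppose that $m=4$, and let $\Lambda\subset\PP^4$ be a linear subspace of dimension $r$ that is not contained in any of the hyperplanes $\{x_i=0\}$, $\{y_j=0\}$.
If $r=1$ and $\Lambda$ contains two nodes of $X$, then $\Lambda\not\subset X$.
If $r\in\{2,3\}$, then $\Lambda$ does not contain $r+2$ nodes that are in linearly general position in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The independence of the forms is clear. We may absorb $a$ and $b$ into the forms.
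The $2m$ forms identify $\PP^m$ with a general subspace $\PP(W)\subset\PP^{2m-1}$,
and $X^\circ$ with its intersection with the torus $\mathbb{T}=\{\prod x_i=\prod y_j\ne 0\}$.
Let $V$ be the quotient of $\CC^{2m}$ by the vector $(1,\ldots,1)$.
For $P\in X^\circ$, the translate $P^{-1}W$ contains this vector, so it gives a point $W_P\in\Gr(m,V)$.
The variety of all pairs $(W,P)$ is isomorphic to $\mathbb{T}\times\Gr(m,V)$.
Thus, for a subset $\Sigma\subset\Gr(m,V)$ of codimension $c$ and general $W$,
the condition $W_P\in\Sigma$ has codimension at least $c$ in $X^\circ$. If $c\geqslant m$, it is never satisfied.

Let $V_l\subset V$ be the cone of vectors $(\xi,\eta)$ such that the first $l$ power sums of $\xi$ and $\eta$ agree.
The set $\{q_1=\cdots=q_l=0\}$ is identified with $W_P\cap V_l$.
The cone $V_m$ is the union of the $m!$ subspaces $L_\pi=\{\xi_i=\eta_{\pi(i)}\}$, which have codimension $m$.
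Hence $V_l$ has codimension $l$ for all $l\leqslant m$.

The point $P$ is singular exactly when $W_P\subset V_1$, which is a condition of codimension $m$. This gives (1).
The lines in $X$ through $P$ sweep out $W_P\cap V_m$.
So $e(P)\geqslant e$ means that $\dim(W_P\cap L_\pi)\geqslant e$ for some $\pi$, which is a Schubert condition of codimension $e^2$.
The locus where $e(P)\geqslant e$ has dimension at least $e$ if it is not empty. This gives (2).

For (3), set $s=m-2e+1$. Then $s\geqslant 1$ by (2).
Let $\Sigma$ be the set of $W^\prime\in\Gr(m,V)$ that contain an $e$-dimensional subspace $U$ of a fixed $L_\pi$,
and satisfy $\dim(W^\prime\cap V_e)\geqslant m-e+1$.
General vectors $u_1,\ldots,u_s$ in a largest component of $W^\prime\cap V_e$ are linearly independent modulo $U$.
Counting the tuples $(U,u_1,\ldots,u_s,W^\prime)$ in two ways, we get
$$
\dim\Sigma+s(m-e+1)\leqslant e(m-1-e)+s(2m-1-e)+(m-e-s)(m-1).
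$$
So $\Sigma$ has codimension at least $e^2+s=m+(e-1)^2$, which gives (3).

For (4), first fix the eight hyperplanes. Only finitely many lines join two nodes,
and each of those in question lies on $X$ for at most one value of $a/b$. This settles the case $r=1$.
Now let $r\in\{2,3\}$. Configurations of $r+2$ points in linearly general position in some $\PP^r\subset\PP^4$ depend on $4(r+2)-(4-r)$ parameters.
Each node lies on four of the hyperplanes. Each hyperplane contains at most $r$ of our points, and these are linearly independent.
So the incidences impose $4(r+2)$ independent conditions on the eight hyperplanes.
This exceeds the number of parameters, so general hyperplanes admit no such configuration.
\end{proof}

These conditions, and those added in the next two lemmas, hold on a non-empty open subset of $\VV$ defined over $\QQ$.
The proof of Theorem~\ref{theorem:canonical} uses nothing else.
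By the Lefschetz principle, it applies to the points of this open set over any field of characteristic zero.

By Lemma~\ref{lemma:general}(1), the pair $(X,\partial)$ is toric in \'etale local coordinates near every point of $\partial$.
The singular locus of $X$ is the union of the subspaces
$$
\Lambda_{I,J}=\{x_i=y_j=0\ \text{for}\ i\in I,\ j\in J\}\cong\PP^{m-4},\qquad |I|=|J|=2.
$$

\begin{lemma}
\label{lemma:Aut}
If $X$ is general, then $\Aut(X)$ is trivial. Two general Cayley--Salmon hypersurfaces are not isomorphic.
\end{lemma}

\begin{proof}
For $m=3$, this is classical \cite[Chapter~9]{Dolgachev}. Let $m\geqslant 4$.
Isomorphisms are linear, since $-K_X\sim H$.
By Lemma~\ref{lemma:general}(2), the divisors $\Pi_{ij}$ are the only linear subspaces of dimension $m-2$ in $X$.
The $2m$ hyperplanes $\{x_i=0\}$, $\{y_j=0\}$ are the only hyperplanes that contain two of them.
So $X$ determines this configuration, which has moduli.

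Suppose that a permutation $\tau$ of the $2m$ hyperplanes is induced by a projective transformation for a general tuple.
Take a set $I$ of $m-1$ forms and four other forms $z_1,z_2,z_3,z_4$. Then $\tau$ preserves the function
$$
\frac{\det(I,z_1,z_2)\det(I,z_3,z_4)}{\det(I,z_1,z_3)\det(I,z_2,z_4)}
$$
on $\VV$. The determinants are distinct irreducible polynomials.
Hence $\tau$ preserves the pair of sets $I\cup\{z_1,z_2\}$ and $I\cup\{z_3,z_4\}$, so it preserves $I$.
As $I$ is arbitrary, $\tau$ is trivial, and then so is the projective transformation.
\end{proof}

The linear relations $\sum\lambda_ix_i=\sum\lambda_i^\prime y_i$ form a projective space $\PP^{m-2}$. Set
$$
X^\vee=\{b\,\lambda_1\cdots\lambda_m=a\,\lambda_1^\prime\cdots\lambda_m^\prime\}\subset\PP^{m-2}.
$$
If $m\geqslant 4$ and $X$ is general, then $X^\vee$ is geometrically irreducible by Bertini's theorem.
Indeed, it is a general linear section, of positive dimension, of an irreducible hypersurface in $\PP^{2m-1}$.

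\begin{lemma}
\label{lemma:class-group}
Suppose that $X$ is given by a general tuple over a field $\FF$, and $X^\vee$ is irreducible over $\FF$.
Then the divisors $\Pi_{ij}$ span $\Cl(X)\otimes\QQ$.
\end{lemma}

\begin{proof}
The fibres of \eqref{equation:torus} are open subsets of linear spaces.
Those of dimension at least $2$ sweep out a subset of codimension at least $4$ by Lemma~\ref{lemma:general}(2).
So a contracted divisor is swept out by a family of one-dimensional fibres that has dimension $m-3$.
If the fibre over $t$ has positive dimension, there is a non-zero relation with $\lambda_i=t_i\lambda_i^\prime$ for all $i$.
Relations in which $j\geqslant 1$ of the pairs $(\lambda_i,\lambda_i^\prime)$ vanish
account for a set of points $t$ of dimension at most $(m-2-2j)+(j-1)<m-3$.
Any other relation determines $t$ and lies on $X^\vee$.
Thus, the morphism \eqref{equation:torus} contracts at most one prime divisor.

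The torus has trivial class group, so this divisor, if it exists, generates $\Cl(X^\circ)$.
A positive multiple of it is the divisor of the pullback of an invariant volume form, while $K_{X^\circ}\sim 0$.
Hence $\Cl(X^\circ)$ is finite, which implies the assertion.
\end{proof}

Observe that $\sum_j\Pi_{ij}\sim H$.
Suppose that a group acts on the scheme $X$, fixes each hyperplane section $\{x_i=0\}$, and permutes the sections $\{y_j=0\}$ transitively.
Averaging, we see that in the situation of Lemma~\ref{lemma:class-group}
\begin{equation}
\label{equation:rank-one}
\text{every invariant class in $\Cl(X)\otimes\QQ$ is a multiple of $H$.}
\end{equation}

We turn to the proof of Theorem~\ref{theorem:canonical}, so we assume that $m\geqslant 4$ and $X$ is general.
For a prime divisor $E$ over $X$, we write $A(E)$ for its log discrepancy.
The first lemma disposes of all centers in $\partial$, and in particular of all singular points of $X$.

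\begin{lemma}
\label{lemma:boundary}
Let $D\in|kH|$ be a divisor that contains none of the $\Pi_{ij}$,
and let $E$ be a prime divisor over $X$ whose center lies in $\partial$. Then $\frac{1}{k}\ord_E(D)\leqslant A(E)-1$.
\end{lemma}

\begin{proof}
Let $Q$ be a general point of the center.
We may assume that the forms vanishing at $Q$ are $x_1,\ldots,x_\alpha$ and $y_1,\ldots,y_\beta$.
Complete them by functions $z_1,z_2,\ldots$ to a system of affine linear coordinates centered at $Q$.
After multiplying $x_1$ by a unit, these coordinates give an \'etale map from a neighborhood of $Q$ in $X$ to the affine toric variety
$$
U=\{x_1\cdots x_\alpha=y_1\cdots y_\beta\}\subset\mathbb{A}^m.
$$
This change does not affect the linear coordinates $x_2,\ldots,x_\alpha,y_2,\ldots,y_\beta,z_1,z_2,\ldots$ on $\Pi_{11}$.

Let $s$ be the affine equation of $D$. Its restriction to $\Pi_{11}$ is a non-zero polynomial of degree at most $k$.
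Choose positive integral weights of the coordinates on $\Pi_{11}$ such that this polynomial has a unique monomial of the smallest weight.
Write this monomial as $s_1s_2$, where $s_1$ involves only $x_i$ and $y_j$, and $s_2$ involves only $z_l$.
Give $x_1$ and $y_1$ weights that exceed the weight of $s_1s_2$ and make the equation of $U$ homogeneous.
This defines a $\mathbb{G}_{\mathrm{m}}$-action on $U$, for which the initial term of $s$ is a multiple of $s_1s_2$.

Set $T=\partial-\frac{1}{k}\divi(s_1)$, where now $\partial=\divi(x_1\cdots x_\alpha)$.
This is a torus invariant $\QQ$-Cartier divisor. It is effective, because $\deg(s_1)\leqslant k$. The toric pair
$$
\Big(U,T+\frac{1}{k}\divi(s_1s_2)\Big)=\Big(U,\partial+\frac{1}{k}\divi(s_2)\Big)
$$
is log canonical, because $\deg(s_2)\leqslant k$.
Pull $s$ back by the map $U\times\mathbb{A}^1\to U$ that extends the action, and divide it by the largest possible power of the coordinate on $\mathbb{A}^1$.
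In an \'etale neighborhood of the origin, we get a degeneration of $(U,T+\frac{1}{k}\divi(s))$ to the toric pair above.
By inversion of adjunction \cite{Kawakita}, the pair $(X,T+\frac{1}{k}D)$ is log canonical at $Q$.

It remains to show that $\ord_E(T)\geqslant 1$. Set $\omega=\ord_E(x_1\cdots x_\alpha)=\ord_E(y_1\cdots y_\beta)$.
Since $\ord_E(x_1)\geqslant 1$ and $\ord_E(y_1)\geqslant 1$, every variable in $s_1$ has order at most $\omega-1$ along $E$.
So $\ord_E(T)\geqslant\omega-(\omega-1)=1$.
\end{proof}

Taking for $D$ a general hyperplane section through $\Lambda_{I,J}$, we see that $X$ is terminal.

\begin{lemma}
\label{lemma:codimension-two}
Let $\cM\subset|kH|$ be a mobile linear system, and let $Z\subset X$ be an irreducible subvariety of codimension $2$ that meets $X^\circ$.
Then $\mult_Z(\cM)\leqslant k$.
\end{lemma}

\begin{proof}
Suppose that $\mult_Z(\cM)>k$. Intersecting two general members of $\cM$, we get $\deg(Z)<m$.
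Let $M\in\cM$ be general. Then $M\vert_{\Pi_{ij}}$ is a hypersurface of degree $k$, so its multiplicity at any point is at most $k$.
Hence $Z\cap\partial\subset\mathrm{Sing}(X)$.
Comparing dimensions, we see that the intersection of $Z$ with each of the $2m$ hyperplanes is a union of subspaces $\Lambda_{I,J}$.

Suppose that $m\geqslant 5$. Let $\Lambda_{I,J}\subset Z$ and $j\notin J$.
A general point of $\Lambda_{I,J}\cap\{y_j=0\}$ lies on exactly five of the hyperplanes, and it belongs to $Z\cap\{y_j=0\}$.
Therefore, we have $\Lambda_{I,J^\prime}\subset Z$ for some $J^\prime\subset J\cup\{j\}$ with $j\in J^\prime$.
Varying $j$, we see that each set $I$ that occurs does so with at least $m-1$ sets $J$.
By the symmetric argument, two distinct sets $I$ with a common element $i$ occur.
Then $Z\cap\{x_i=0\}$ has at least $2m-2$ components, which contradicts $\deg(Z)<m$.

Thus, we have $m=4$, and $Z$ is a curve of degree at most $3$.
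Consider a branch of $Z$ at a node, say at $Q=\{x_1=x_2=y_1=y_2=0\}$.
Let $\alpha_1\geqslant\alpha_2$ and $\beta_1\geqslant\beta_2$ be the orders of $x_1,x_2$ and $y_1,y_2$ on this branch, so that $\alpha_1+\alpha_2=\beta_1+\beta_2$.
If these four numbers are not all equal, then $\beta_1>\alpha_2$.
In this case, take the chart of a small resolution of $Q$ with coordinates $x_2$, $y_2$ and $t=y_1/x_2$.
The branch passes through its origin, so the pullback of $M$ has multiplicity greater than $k$ there.
This is impossible, because $\{t=0\}$ is mapped isomorphically to a neighborhood of $Q$ in $\Pi_{11}$.

So each of the four hyperplanes through $Q$ meets $Z$ at $Q$ with multiplicity $\mult_Q(Z)$.
Intersecting $Z$ with $\{x_1x_2x_3x_4=0\}$, we get
$$
\sum_{Q\in\mathrm{Sing}(X)}\mult_Q(Z)=2\deg(Z).
$$
Hence $Z$ is a line through two nodes, a conic through four nodes, a twisted cubic through six nodes, or a plane cubic through at least five nodes.
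In the last case, no four of the nodes are collinear, so some four of them are in linearly general position.
Each case contradicts Lemma~\ref{lemma:general}(4).
\end{proof}

The next estimate is the heart of the proof.
A hyperplane $\{x_i=y_j\}$ contains $\Pi_{ij}$, so a part of the degree is lost in $\partial$ each time we cut by such a hyperplane.

\begin{lemma}
\label{lemma:multiplicity}
Let $Y\subset X$ be an irreducible subvariety of codimension $c$, and let $P\in Y\cap X^\circ$. Then
$$
\frac{\mult_P(Y)}{\deg(Y)}\leqslant\frac{c+1+e(P)}{m}.
$$
\end{lemma}

\begin{proof}
Set $e=e(P)$ and $d=\dim(Y)=m-1-c$. We may assume that $d\geqslant e$, since otherwise the right hand side exceeds $1$.
Scale the forms so that they all take the value $1$ at $P$.
In the identity $x_1\cdots x_m=y_1\cdots y_m$ on $Y$, cancel as many pairs $x_i$, $y_j$ that are equal on $Y$ as possible.
Let $\kappa(Y)$ be the number of factors left on each side.
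We prove by induction on $d$ that
$$
\kappa\cdot\mult_P(Y)\leqslant(\kappa-d+e)\deg(Y)
$$
for every integer $\kappa\geqslant\kappa(Y)$. The lemma is the case $\kappa=m$.

For $d=e$, there is nothing to prove. Let $d>e$.
If $\kappa(Y)=0$, then $Y$ lies in a linear subspace $\{x_i=y_{\pi(i)}\}\subset X$ through $P$, which is impossible.
Since $\kappa(Y)\ne 1$, we have $l=\kappa(Y)\geqslant 2$.
We may assume that the remaining forms are $x_1,\ldots,x_l$ and $y_1,\ldots,y_l$.
Let $D_i$ and $D_j^\prime$ be their divisors on the normalization of $Y$. Then $\sum D_i=\sum D_j^\prime$.
Comparing coefficients, we get
$$
\sum_{j=1}^{l}\min\big(D_i,D_j^\prime\big)\geqslant D_i.
$$
Hence $\min(D_i,D_j^\prime)$ has degree at least $\frac{1}{l}\deg(Y)$ for some $i,j\leqslant l$.

The hyperplane $\{x_i=y_j\}$ contains $P$ and does not contain $Y$.
The cycle that it cuts on $Y$ contains the image of $\min(D_i,D_j^\prime)$, which lies in $\partial$.
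Let $Y^\prime$ be the part of this cycle formed by the components through $P$. Then $\mult_P(Y^\prime)\geqslant\mult_P(Y)$ and
$$
\deg(Y^\prime)\leqslant\frac{l-1}{l}\deg(Y)\leqslant\frac{\kappa-1}{\kappa}\deg(Y).
$$
One more pair cancels on every component of $Y^\prime$.
So, by induction, we have $(\kappa-1)\mult_P(Y^\prime)\leqslant(\kappa-d+e)\deg(Y^\prime)$, and the required inequality follows.
\end{proof}

We combine this lemma with two local inequalities.
Let $\cM$ be a mobile linear system on a smooth variety, and let $\mathcal{Z}$ be the intersection cycle of two general members of $\cM$.
\begin{itemize}
\item \emph{The $4n^2$-inequality} \cite[Chapter~2]{Pukhlikov}.
If $Z$ is a center of non-canonical singularities of $\frac{1}{k}\cM$ of codimension at least $3$, then $\mult_Z(\mathcal{Z})>4k^2$.
\item \emph{The $8n^2$-inequality} of Cheltsov and Pukhlikov, see \cite{Pukhlikov8} or \cite[Chapter~2]{Pukhlikov}.
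Suppose that the dimension is at least $4$, and $\frac{1}{k}\cM$ is canonical in a punctured neighborhood of a point $P$, but not at $P$.
Let $\mathcal{Z}^+$ be the strict transform of $\mathcal{Z}$ on the blow up of $P$.
Then the exceptional divisor contains a linear subspace $\Lambda$ of codimension $2$ such that $\mult_P(\mathcal{Z})+\mult_\Lambda(\mathcal{Z}^+)>8k^2$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{theorem:canonical}]
We have already seen that $X$ is terminal. Suppose that $(X,\frac{1}{k}\cM)$ is not canonical,
and let $Z$ be a center of non-canonical singularities of the largest dimension.
By Lemmas~\ref{lemma:boundary} and \ref{lemma:codimension-two}, it meets $X^\circ$ and has codimension at least $3$.
Let $P$ be a general point of $Z$, and set $e=e(P)$. The cycle $\mathcal{Z}$ has degree $mk^2$.
The $4n^2$-inequality and Lemma~\ref{lemma:multiplicity} give
$$
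4k^2<\mult_P(\mathcal{Z})\leqslant(3+e)k^2,
$$
so $e\geqslant 2$. By Lemma~\ref{lemma:general}(2), the codimension of $Z$ is at least $4$, and $e<m-3$.

We claim that some hyperplane section $H$ meets $\mathcal{Z}$ properly and satisfies
\begin{equation}
\label{equation:eight}
\mult_P(\mathcal{Z}\cdot H)>8k^2.
\end{equation}
This is clear if $\mult_P(\mathcal{Z})>8k^2$, so assume the contrary.
Cut $X$ by $\dim(Z)$ general hyperplanes through $P$, and apply the $8n^2$-inequality to the result.
The linear space that we obtain is a component of the projectivized tangent cone of the restricted cycle.
So it is a component of a general linear section of a component $\Lambda$ of the projectivized tangent cone of $\mathcal{Z}$.
This section has positive dimension, so it is irreducible. Thus $\Lambda$ is a linear subspace of codimension $2$ in $\PP(T_PX)$.
General sections preserve both multiplicities in the inequality, so $\mult_P(\mathcal{Z})+\mult_\Lambda(\mathcal{Z}^+)>8k^2$.

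The subspace $\Lambda$ corresponds to a linear space $\PP^{m-3}\subset\PP^m$ through $P$, which is not contained in $X$ because $e<m-3$.
Hence a general hyperplane section $H$ through this $\PP^{m-3}$ contains no component of $\mathcal{Z}$.
The strict transform of $H$ contains $\Lambda$, so
$\mult_P(\mathcal{Z}\cdot H)\geqslant\mult_P(\mathcal{Z})+\mult_\Lambda(\mathcal{Z}^+)$. This proves \eqref{equation:eight}.

Thus, for $c=3$, there is an irreducible subvariety $Y_c\subset X$ of codimension $c$ such that
\begin{equation}
\label{equation:ratio}
\frac{\mult_P(Y_c)}{\deg(Y_c)}>\frac{2(c+1)}{m}.
\end{equation}
If $c\leqslant e-2$, we can increase $c$ using Pukhlikov's hypertangent divisors \cite[Chapter~3]{Pukhlikov}.
In the notation of \eqref{equation:Taylor}, consider the polynomials $(q_1+\cdots+q_l)g$,
where $l\leqslant c+1$, and $g$ is homogeneous of degree $c+1-l$.
They have degree at most $c+1$, and their restrictions to $X$ vanish at $P$ to order at least $c+2$.
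If all of them vanish on $Y_c$, then $q_1,\ldots,q_{c+1}$ vanish on $Y_c$, and $q_1,\ldots,q_{c+2}$ vanish on its tangent cone at $P$.
Since this cone has dimension $m-c-1$, this contradicts Lemma~\ref{lemma:general}(3).
So one of these polynomials cuts $Y_c$ properly, and some component $Y_{c+1}$ of the intersection satisfies \eqref{equation:ratio} with $c$ replaced by $c+1$.

Therefore, we may assume that $c+1\geqslant e$ in \eqref{equation:ratio}. This contradicts Lemma~\ref{lemma:multiplicity}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:norm}]
Let $y_1,\ldots,y_m$ be the conjugates of $y$.
The tuples of forms obtained in this way are Zariski dense, so our hypersurface is a general Cayley--Salmon hypersurface over~$\overline{\FF}$.
By \eqref{equation:rank-one}, its class group over $\FF$ has rank $1$.
It remains to apply Theorem~\ref{theorem:canonical}, the Noether--Fano inequality and Lemma~\ref{lemma:Aut}.
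\end{proof}

We need one more consequence of Theorem~\ref{theorem:canonical}.
Its proof follows Stibitz and Zhuang~\cite{StibitzZhuang}, and uses the projection argument of Cheltsov and Park \cite{CheltsovPark}.
For background on K-stability, see \cite{Xu}.

\begin{lemma}
\label{lemma:K-stable}
A general Cayley--Salmon hypersurface is K-stable.
\end{lemma}

\begin{proof}
For $m=3$, see \cite{Tian}. Let $m\geqslant 4$ and $r=m-1$.
Since K-stability is an open condition, it suffices to treat one hypersurface $X$ as in Corollary~\ref{corollary:norm}.
Let $E$ be a geometrically irreducible divisor over $X$ defined over $\FF$, and set $A=A(E)$.
Let $\tau$ be the supremum of $\ord_E(D)$ over effective $\QQ$-divisors $D\sim_\QQ H$ defined over $\FF$. Set
$$
\rho(t)=-\frac{1}{H^r}\cdot\frac{d}{dt}\vol(H-tE),\qquad S=\int_0^\tau t\rho(t)\,dt.
$$
By \cite[Corollary~4.14]{Zhuang}, the variety $X_{\overline{\FF}}$ is K-polystable if $S<A$ for all such $E$.
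Then it is K-stable by Lemma~\ref{lemma:Aut}. Since $S<\tau$, we may assume that $\tau>A$.

By \eqref{equation:rank-one}, there is $D\sim_\QQ H$ with $\FF$-irreducible support such that $\ord_E(D)>A$.
It is unique. Indeed, multiples of two such divisors would span a mobile pencil contradicting Theorem~\ref{theorem:canonical}.
Hence $\tau=\ord_E(D)$, and every effective $D^\prime\sim_\QQ H$ defined over $\FF$ with $\ord_E(D^\prime)\geqslant t\geqslant A$ contains $\frac{t-A}{\tau-A}D$.
So $\vol(H-tE)$ is proportional to $(\tau-t)^r$ on $[A,\tau]$.
On $[0,A]$, we have $\rho(t)\geqslant\rho(A)(t/A)^{r-1}$, because $\rho^{1/(r-1)}$ is concave. This gives
$$
S-A=\int_0^\tau(t-A)\rho(t)\,dt\leqslant\rho(A)\,\frac{(\tau-A)^2-A^2}{r(r+1)}.
$$
So it is enough to prove that $\tau<2A$, which holds if $(X,\frac{1}{2}D)$ is klt.

Suppose that it is not. If $D$ contains some $\Pi_{ij}$, then $D=\{x_i=0\}$, and $(X,D)$ is log canonical, which is not the case.
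So $(X,\frac{1}{2}D)$ is klt near $\partial$ by Lemma~\ref{lemma:boundary}.
Since $\partial$ is ample, the non-klt locus is a finite subset of $X^\circ$. Let $P$ be one of its geometric points.
A general linear projection $\pi\colon X_{\overline{\FF}}\to\PP^{m-1}$ is \'etale at $P$, and no other point of $\mathrm{Supp}(D)$ is mapped to $\pi(P)$.
So $\pi(P)$ is an isolated point of the subscheme defined by the multiplier ideal $\mathcal{J}$ of $\frac{1}{2}\pi_*(D)$.
This divisor has degree $\frac{m}{2}<m-1$, so $H^1(\mathcal{J}(-1))=0$ by Nadel's vanishing theorem.
Then $\mathcal{O}_{\PP^{m-1}}(-1)$ has a non-zero section, which is absurd.
\end{proof}

Now we construct the subgroups in Theorem~\ref{theorem:main}.
Let $G$ be a group of order $m\geqslant 2$, and write $n=2m-2+s$ with $s\geqslant 0$.
\begin{itemize}
\item If $m\geqslant 3$, index the forms $y_j$ by the elements of $G$, and let $G$ act on $\VV$ by permuting them.
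Set $B=\PP^{m-1}\times\PP^s$ and $L=\mathcal{O}_B(1,1)$.
Let $G$ act by the regular representation on the first factor, and trivially on the second.
\item If $m=2$, set $\VV=(\CC^3)^8$. Instead of the hypersurface \eqref{equation:CS}, use the del Pezzo surface of degree $1$
obtained by blowing up the corresponding eight points of $\PP^2$.
Set $B=\PP^s$ and $L=\mathcal{O}_B(1)$. Let $G$ act trivially on $\VV$ and $B$.
\end{itemize}
A general del Pezzo surface of degree $1$ is K-stable \cite{Tian}, and its only non-trivial automorphism is the Bertini involution \cite{DolgachevIskovskikh}.
In both cases, let $\VV^\circ\subset\VV$ be a dense open $G$-invariant cone over which our varieties are K-stable and satisfy all the generality conditions above.

Let $\mathbb{S}_d$ be the space of $G$-invariant sections of $\VV\otimes L^{d}$.
Suppose that $\sigma\in\mathbb{S}_d$ takes values in $\VV^\circ$ at general points of $B$.
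Then $\sigma$ defines a Fano variety $\cX$ over $\KK=\CC(B)$, which is rational over $\KK$.
If $m\geqslant 3$, the equation \eqref{equation:CS} of $\cX$ has $G$-invariant coefficients,
so the action of $G$ on $\KK$ extends to an action on the scheme $\cX$.
If $m=2$, we let $G$ act on $\cX$ by the Bertini involution.
The function field of $\cX$ is purely transcendental of degree $n$ over $\CC$. Thus, we get a subgroup
$$
G\cong G_\sigma\subset\Bir(\PP^n),
$$
which is well defined up to conjugation. We will show that it has the required properties for a suitable $d$ and general $\sigma$.

\begin{lemma}
\label{lemma:generic-fibre}
Suppose that $d$ is large and divisible by $3$, and $\sigma$ is general.
Let $\cM$ be a non-trivial $G$-invariant mobile linear system on $\cX$.
Then $\cM\sim_\QQ-kK_{\cX}$ for some rational $k>0$, and the pair $(\cX,\frac{1}{k}\cM)$ is canonical.
\end{lemma}

\begin{proof}
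For $m\geqslant 4$, use \eqref{equation:rank-one}, and apply Theorem~\ref{theorem:canonical} to a multiple of $\cM$.
For $m=2$, the classes fixed by the Bertini involution are the multiples of $K_\cX$, and $K_{\cX}^2=1$ gives $\mult_P(\cM)\leqslant k$ for every point $P$.

Let $m=3$. The invariant sections of $L^d$ have no common zeros and define a finite morphism.
We choose the coefficients $a$ and $b$ among them, after the linear forms have been chosen.
By Bertini's theorem, the binary cubic $b\lambda_1\lambda_2\lambda_3-a\lambda_1^\prime\lambda_2^\prime\lambda_3^\prime$ is irreducible over $\KK$.
So \eqref{equation:rank-one} holds.

The surface $\cX$ descends to a cubic surface over $\FF=\KK^G$.
If $(\cX,\frac{1}{k}\cM)$ is not canonical, then $\cM^2=3k^2$ shows that this cubic has a closed point of degree at most $2$.
Then it has an $\FF$-point $P$, because a line over $\FF$ passes through any point of degree $2$.

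The divisor $\{a=0\}\subset B$ is prime. Let $\nu$ be the corresponding $G$-invariant valuation of~$\KK$.
After dividing $\sigma$ by $b$, we may assume that $b=1$ and $\nu(a)=1$,
that the six forms are integral for $\nu$, and that any four of them are linearly independent modulo $\nu$.
Scale the coordinates of $P$ in $\FF$ so that their smallest valuation is $0$. The elements $y_j(P)$ are conjugate, so
$$
1+\nu\big(x_1(P)\big)+\nu\big(x_2(P)\big)+\nu\big(x_3(P)\big)=3\nu\big(y_j(P)\big)
$$
for every $j$. Hence all $y_j(P)$ and at least one $x_i(P)$ have positive valuation.
So four of the forms vanish at the reduction of $P$, which is a contradiction.
\end{proof}

We will use the following facts \cite{LXZ,XuZhuang,Xu}.
K-polystable Fano varieties of given dimension and degree are parametrized by a projective moduli space, on which the CM line bundle is ample.
Moreover, a K-semistable Fano variety over the fraction field of a discrete valuation ring essentially of finite type
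extends to a $\QQ$-Gorenstein family of K-semistable Fano varieties after a finite base change.

Embed the moduli space by a multiple of the CM line bundle.
Then the moduli map of our family over $\VV^\circ$ has the form $\psi=[\psi_0:\psi_1:\cdots]$,
where the $\psi_i$ are homogeneous polynomials on $\VV$ of the same degree $\ell$ without common factors. We may assume that $\psi_0\ne 0$.
The map $\psi$ is not constant, since our varieties are K-stable and not all isomorphic. So $\ell\geqslant 1$.

The next lemma uses weak positivity together with basis type divisors, as in the work of Codogni and Patakfalvi \cite{CodogniPatakfalvi} and of Xu and Zhuang \cite{XuZhuang}.
The point is that its constant depends neither on $\sigma$ nor on the boundary $\Delta$.
For a morphism $f\colon W\to B^\prime$, we call a divisor \emph{$f$-exceptional} if its image has codimension at least $2$.

\begin{lemma}
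\label{lemma:positivity}
There is a rational number $c_0>0$, depending only on $m$ and $\psi$, with the following property.
Let $B^\prime$ be a smooth projective model of $B$ on which $\psi\circ\sigma$ is a morphism, and let $\Psi^\prime$ be the pullback of a hyperplane to $B^\prime$.
Let $f\colon W\to B^\prime$ be a morphism from a smooth projective variety whose generic fibre has a birational morphism to $\cX$,
and let $R\subset W$ be the closure of the reduced exceptional divisor of the latter morphism.
Let $\Delta$ be a smooth prime divisor, not contained in $R$, taken with a rational coefficient in $(0,\frac{1}{4}]$. Suppose that
\begin{itemize}
\item the divisor $\Delta+R$ has simple normal crossing support;
\item the image $\Delta_\cX$ of $\Delta$ on $\cX$ satisfies $K_\cX+\Delta_\cX\sim_\QQ 0$;
\item the components of $R$ have non-negative discrepancies with respect to $(\cX,\Delta_\cX)$.
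\end{itemize}
Then $K_{W/B^\prime}+\Delta-c_0f^*\Psi^\prime$ is the sum of a pseudo-effective divisor and an $f$-exceptional divisor.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.8]{Birkar}, for $\frac{1}{2}$-log canonical projective pairs of bounded dimension and degree,
the log canonical thresholds of effective divisors of bounded degree are bounded away from zero.
The pair $(\cX,\Delta_\cX)$ is $\frac{1}{2}$-log canonical, and $-3K_\cX$ is very ample.
So there is a rational $\epsilon\in(0,1)$, depending only on $m$, such that $(\cX,(1+\epsilon)\Delta_\cX)$ is log canonical.

Set $V_j=H^0(\cX,-jK_\cX)$. Choose $j_0>0$ and $u_0\in V_{j_0}$ with $\divi(u_0)=j_0\Delta_\cX$.
We view the elements of $V_j$ as rational sections of $-jK_{W/B^\prime}$.
For a prime divisor $E\subset W$ that dominates a prime divisor $P\subset B^\prime$, and for $u\in V_j$, set
$$
m_E=\ord_E(f^*P),\qquad w_E(u)=\frac{\ord_E(u)}{m_E},\qquad \gamma_P=\max_{E}\frac{w_E(u_0)}{j_0},
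$$
where the maximum is taken over all $E$ dominating $P$. Almost all $\gamma_P$ vanish. Set $\Theta=\sum\gamma_PP$.
Let us represent $K_{W/B^\prime}$ by $-\frac{1}{j_0}\divi(u_0)$.
The horizontal coefficients of $K_{W/B^\prime}+\Delta$ are then the discrepancies of $(\cX,\Delta_\cX)$.
So, by the definition of $\Theta$, the divisor $K_{W/B^\prime}+\Delta+f^*\Theta$ is effective up to $f$-exceptional divisors.
It remains to find $c_0$ such that $-\Theta-c_0\Psi^\prime$ is pseudo-effective.

Take a finite Galois cover $\varrho\colon B^{\prime\prime}\to B^\prime$ from a normal variety such that
the pullback of $\cX$ extends to a family of K-semistable Fano varieties outside a subset of codimension $2$ in $B^{\prime\prime}$.
For sufficiently divisible $j$, let $\mathcal{V}_j$ be the direct image of the $j$-th relative anticanonical sheaf of this family, and let $N_j$ be its rank.
The leading term of $c_1(\mathcal{V}_j)$ in $j$ is a negative multiple of the CM class. Hence
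\begin{equation}
\label{equation:CM}
\lim_{j\to\infty}\frac{c_1(\mathcal{V}_j)}{jN_j}=-\varkappa\,\varrho^*\Psi^\prime
\end{equation}
for a rational constant $\varkappa>0$ that depends only on $m$ and $\psi$.

For sufficiently divisible $l$, set $j=\epsilon l$ and
$$
\mathcal{E}=f_*\mathcal{O}_W\Big(l\big(K_{W/B^\prime}+(1+\epsilon)\Delta+R\big)\Big).
$$
Direct images of relative pluricanonical sheaves of log canonical pairs are weakly positive \cite[Theorem~1.1]{Fujino}.
So $c_1(\mathcal{E})$ is pseudo-effective.
Since $(\cX,(1+\epsilon)\Delta_\cX)$ is log canonical, the map $u\mapsto u/u_0^{(1+\epsilon)l/j_0}$ identifies $V_j$ with the generic fibre of $\mathcal{E}$.
Thus, the sheaves $\varrho^*\mathcal{E}$ and $\mathcal{V}_j$ have the same generic fibre. Let us compare them in codimension $1$.

Let $P^{\prime\prime}\subset B^{\prime\prime}$ be a prime divisor over $P\subset B^\prime$, with local equation $\varpi$ and ramification index~$\iota$.
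Let $E$ be a divisor that computes $\gamma_P$.
Extend $\frac{1}{m_E}\ord_E$ to a valuation $v$ of the function field of the K-semistable family that is centered over $P^{\prime\prime}$, and extend $w_E$ accordingly.
Choose a local basis $u_1,\ldots,u_{N_j}$ of $\mathcal{V}_j$ at $P^{\prime\prime}$ and integers $n_i$
such that the elements $\varpi^{n_i}u_i$ form a local basis of $\varrho^*\mathcal{E}$.
The sections of $\mathcal{E}$ have no poles along $E$, so
\begin{equation}
\label{equation:lattice}
\frac{n_i}{\iota}+w_E(u_i)\geqslant(1+\epsilon)l\gamma_P.
\end{equation}

Let $A_v\geqslant 0$ be the log discrepancy of $v$ for the pair formed by the K-semistable family and its fibre over $P^{\prime\prime}$.
It does not depend on $j$, and it vanishes for almost all $P^{\prime\prime}$.
Let $D_i$ be the divisor of $u_i$ on this family.
Near $E$, the relative log canonical divisor $K_W+E-f^*(K_{B^\prime}+P)$ is equal to $K_{W/B^\prime}-(m_E-1)E$, and it is compatible with finite base change.
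Therefore, we have
$$
w_E(u_i)=v(D_i)-j\Big(A_v+\frac{m_E-1}{m_E}\Big)\leqslant v(D_i)-jA_v.
$$
The divisor $\frac{1}{jN_j}\sum D_i$ restricts to a $j$-basis type divisor on the fibre over $P^{\prime\prime}$.
Let $\delta_j$ be the infimum of the log canonical thresholds of such divisors.
Inversion of adjunction gives $\sum v(D_i)\leqslant jN_jA_v/\delta_j$.
Moreover, we have $\lim\delta_j\geqslant 1$, because the fibre is K-semistable \cite{BlumJonsson}.
Summing \eqref{equation:lattice} over $i$, we get
$$
\frac{1}{lN_j}\sum_{i}n_i\geqslant\iota(1+\epsilon)\gamma_P-\iota\epsilon A_v\Big(\frac{1}{\delta_j}-1\Big).
$$
The number $\sum n_i$ is the coefficient of $P^{\prime\prime}$ in $c_1(\mathcal{V}_j)-\varrho^*c_1(\mathcal{E})$. So the class
$$
\epsilon\,\frac{c_1(\mathcal{V}_j)}{jN_j}-(1+\epsilon)\varrho^*\Theta-\frac{\varrho^*c_1(\mathcal{E})}{lN_j}
$$
becomes effective after adding a divisor with fixed support whose coefficients tend to $0$ as $l\to\infty$.
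Push this forward to $B^\prime$, and pass to the limit using \eqref{equation:CM}.
We see that $-\epsilon\varkappa\Psi^\prime-(1+\epsilon)\Theta$ is pseudo-effective. Thus, we can take $c_0=\frac{\epsilon\varkappa}{1+\epsilon}$.
\end{proof}

Next, we choose $d$ and $\sigma$. Let $\Psi\subset|L^{\ell d}|$ be the linear system spanned by the sections $\psi_i(\sigma)$.

\begin{lemma}
\label{lemma:base}
There are a rational number $c\in(0,c_0]$ and arbitrarily large $d$ divisible by $3$ such that the following holds for general $\sigma\in\mathbb{S}_d$.
\begin{enumerate}
\item The linear system $\Psi$ is mobile, the pair $(B,c\Psi)$ is canonical, and $K_B+c\Psi$ is ample.
\item Every $h\in\Bir(B)$ with $\psi\circ\sigma\circ h=\psi\circ\sigma$ is induced by an element of $G$.
\end{enumerate}
Moreover, for a fixed $\sigma$ satisfying \textup{(1)}, the sections $\sigma^\prime$ that satisfy \textup{(1)} and
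$\psi\circ\sigma^\prime\circ h=\psi\circ\sigma$ for some $h\in\Bir(B)$ lie in a proper closed subset of $\mathbb{S}_d$.
\end{lemma}

\begin{proof}
We may assume that $B$ is not a point. Let $\overline{G}$ be the image of $G$ in $\Aut(B)$.
It acts freely outside a subset of codimension $2$, and it acts freely on the set of torus fixed points of $B$.
By interpolation and averaging, for any $N$ and all $d\gg N$,
the values of $\sigma\in\mathbb{S}_d$ can be prescribed arbitrarily at any $N$ points that lie in distinct free $\overline{G}$-orbits.
The common zeros of the polynomials $\psi_i$ have codimension at least $2$ in $\VV$.
So $\Psi$ is mobile for $d\gg 0$ and general $\sigma$.

Fix $d_0$ divisible by $3$ and $\sigma_0\in\mathbb{S}_{d_0}$ such that $\psi_0(\sigma_0)$ does not vanish at any torus fixed point.
Let $\sigma_q\in\mathbb{S}_{qd_0}$ be the pullback of $\sigma_0$ by the equivariant map $B\to B$ that raises all coordinates to the $q$-th power.
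This map restricts to an \'etale selfmap of each torus orbit.
The section $\psi_0(\sigma_0)$ is non-zero on the closure of each orbit, which is a product of projective spaces.
Hence $\psi_0(\sigma_q)$ has multiplicity at most $2\ell d_0$ at every point of $B$.
By semicontinuity, the same is true for $\psi_0(\sigma)$ with general $\sigma\in\mathbb{S}_{qd_0}$.
So $(B,c\Psi)$ is canonical for $c=\min\{c_0,\frac{1}{2\ell d_0}\}$.
This number does not depend on $q$, so $K_B+c\Psi$ is ample for $d=qd_0\gg 0$. This proves (1).

Let $\sigma$ and $\sigma^\prime$ satisfy (1), and let $\psi\circ\sigma^\prime\circ h=\psi\circ\sigma$.
Take a smooth model $B^\prime$ that resolves $h$ and $\psi\circ\sigma$.
Both morphisms $B^\prime\to B$ are the ample model of $K_{B^\prime}+c\Psi^\prime$. So $h\in\Aut(B)$.

Set $N=\dim\Aut(B)+1$. If $h\in\Aut(B)\setminus\overline{G}$, and $P_1,\ldots,P_N$ are general points of $B$,
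then the $2N$ points $P_i$ and $h(P_i)$ lie in distinct free orbits.
Since $\psi$ is not constant, the equality $\psi\circ\sigma\circ h=\psi\circ\sigma$ imposes at least $N$ conditions on $\sigma$.
So a general $\sigma$ satisfies it for no such $h$. This proves (2).
The last assertion follows from the same count, applied to the values of $\sigma^\prime$ at the points $h(P_i)$.
\end{proof}

From now on, we fix $d$ and $\sigma$ for which Lemmas~\ref{lemma:generic-fibre} and \ref{lemma:base} hold.

\begin{proposition}
\label{proposition:rigid}
Let $\pi\colon Y\to S$ be a $G$-equivariant surjective morphism with connected fibres between normal projective $G$-varieties.
Suppose that $Y$ is terminal, $-K_Y$ is $\pi$-ample, and $\dim(S)<\dim(Y)$.
Then every $G$-equivariant isomorphism $\CC(Y)\cong\KK(\cX)$ over $\CC$ identifies $\CC(S)$ with $\KK$,
and induces an isomorphism between the generic fibre of $\pi$ and $\cX$.
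\end{proposition}

\begin{proof}
Choose an ample divisor $A$ on $S$ with $G$-invariant class such that $-K_Y+\pi^*A$ is ample.
Let $\cM=|k(-K_Y+\pi^*A)|$ be very ample, where $k\geqslant 4$.
By flattening \cite[Lemma~7.3]{Viehweg}, there are $B^\prime\to B$ and $f\colon W\to B^\prime$ as in Lemma~\ref{lemma:positivity},
together with a birational morphism $g\colon W\to Y$ that contracts all $f$-exceptional divisors.
We may assume that $R$ has simple normal crossings.
Let $M$ be the pullback to $W$ of a general member of $\cM$. Since $Y$ is terminal, we have
\begin{equation}
\label{equation:Y}
K_W+\frac{1}{k}M\sim_\QQ g^*\pi^*A+E_Y,
\end{equation}
where $E_Y$ is effective, and its components are exactly the $g$-exceptional divisors.

Let $\cM_\cX$ be the strict transform of $\cM$ on $\cX$.
By Lemma~\ref{lemma:generic-fibre}, we have $\cM_\cX\sim_\QQ-\lambda kK_\cX$ for some $\lambda>0$, and $(\cX,\frac{1}{\lambda k}\cM_\cX)$ is canonical.
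Pushing \eqref{equation:Y} forward to $\cX$, we get $\lambda\geqslant 1$.
So Lemma~\ref{lemma:positivity} applies to $\Delta=\frac{1}{\lambda k}M$.
Together with Lemma~\ref{lemma:base}(1), it shows that $K_W+\Delta$ is the sum of the pullback of the ample divisor $K_B+c\Psi$,
a pseudo-effective divisor, and an $f$-exceptional divisor.

Let $\Gamma$ be a general complete intersection curve in a general fibre of $\pi$.
The morphism $g$ is an isomorphism near $\Gamma$, so we can view $\Gamma$ as a curve on $W$.
It moves in a covering family and misses the $f$-exceptional divisors.
Hence $(K_W+\Delta)\cdot\Gamma\geqslant 0$, with strict inequality unless $\Gamma$ is mapped to a point of $B$.
On the other hand, we have
$$
(K_W+\Delta)\cdot\Gamma=\Big(\frac{1}{\lambda}-1\Big)\big(-K_Y\cdot\Gamma\big)\leqslant 0.
$$
So $\lambda=1$, and general fibres of $\pi$ are mapped to points of $B$. This gives $\KK\subseteq\CC(S)$.

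On the generic fibre of $f$, the divisor $K_W+\Delta$ is $\QQ$-linearly equivalent to an effective divisor $E_\cX$ that is exceptional over $\cX$.
So its Iitaka dimension there is zero. By \eqref{equation:Y}, this implies that $\CC(S)\subseteq\KK$.
Thus, we get a $G$-equivariant birational map $Y_\KK\dasharrow\cX$ over $\KK$, where $Y_\KK$ is the generic fibre of $\pi$.
By \eqref{equation:Y} again, the restriction of $E_Y$ to the generic fibre of $f$ is $\QQ$-linearly equivalent to $E_\cX$, so it is equal to $E_\cX$.
Therefore, the inverse map $\cX\dasharrow Y_\KK$ contracts no divisors.

Suppose that $Y_\KK\dasharrow\cX$ contracts some divisors, and let $F$ be their sum.
For sufficiently large and divisible $l$, the $G$-invariant linear system of Weil divisors $|-lK_{Y_\KK}-F|$ is mobile.
Let $\mathcal{N}\subset|-lK_\cX|$ be its strict transform.
Then the components of $F$ have discrepancy $-\frac{1}{l}$ with respect to $(\cX,\frac{1}{l}\mathcal{N})$, which contradicts Lemma~\ref{lemma:generic-fibre}.
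So $Y_\KK\dasharrow\cX$ is an isomorphism in codimension $1$ between Fano varieties. Hence it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $\widehat{G}\subset\Bir(\PP^n)$ be the group of transformations that preserve the subfield $\KK$ and induce automorphisms of the scheme $\cX$.
We claim that $\widehat{G}=G_\sigma$.
An element of $\widehat{G}$ induces a birational selfmap $h$ of $B$, and it gives isomorphisms between the fibres over $P$ and $h(P)$ for general $P\in B$.
So $\psi\circ\sigma\circ h=\psi\circ\sigma$.
By Lemma~\ref{lemma:base}(2), our element acts trivially on $\KK$ after we multiply it by an element of $G_\sigma$.
Then it is trivial if $m\geqslant 3$ by Lemma~\ref{lemma:Aut}, and it is a power of the Bertini involution if $m=2$. This proves the claim.

Let $G^\prime$ be an algebraic subgroup of $\Bir(\PP^n)$ that contains $G_\sigma$.
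It acts regularly on a smooth projective model of $\PP^n$ \cite{BlancFurter,Brion}.
The Minimal Model Program with scaling of a $G^\prime$-invariant ample class is $G^\prime$-equivariant \cite{BCHM,ProkhorovMMP}.
It ends with a $G^\prime$-equivariant morphism $\pi\colon Y\to S$ that satisfies the hypotheses of Proposition~\ref{proposition:rigid}.
The group $G^\prime$ acts on the generic fibre of $\pi$, so this proposition gives $G^\prime\subseteq\widehat{G}=G_\sigma$.
Thus, the subgroup $G_\sigma$ is maximal.

Now let $h\in\Bir(\PP^n)$ normalize $G_\sigma$, and take $\pi\colon Y\to S$ as above for $G^\prime=G_\sigma$.
Composing the identification $\CC(Y)\cong\KK(\cX)$ with $h$, we get a second identification.
It is equivariant once the action on $Y$ is twisted by an automorphism of $G$.
Applying Proposition~\ref{proposition:rigid} to both identifications, we get $h\in\widehat{G}=G_\sigma$.

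Finally, suppose that $G_\sigma$ and $G_{\sigma^\prime}$ are conjugate,
where $\sigma^\prime$ also satisfies Lemmas~\ref{lemma:generic-fibre} and~\ref{lemma:base}.
The same argument gives $h\in\Bir(B)$ such that $\psi\circ\sigma^\prime\circ h=\psi\circ\sigma$.
By Lemma~\ref{lemma:base}, each conjugacy class arises only from sections in a proper closed subset of $\mathbb{S}_d$.
Countably many such subsets cannot cover a dense open subset of $\mathbb{S}_d$, so there are uncountably many conjugacy classes.
\end{proof}

Corollary~\ref{corollary:centralizer} is the case of a cyclic group. We finish by writing this case out.

\begin{example}
\label{example:cyclic}
Let $m\geqslant 3$, and let $\theta$ be the cyclic permutation of the coordinates on $\PP^{m-1}$.
For $d$ as in Lemma~\ref{lemma:base}, take general $\theta$-invariant forms $a$, $b$ of bidegree $(d,0)$
and $x_1,\ldots,x_m$ of bidegree $(d,1)$ on $\PP^{m-1}\times\PP^m$.
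Let $y$ be a general form of bidegree $(d,1)$. Then
$$
\big\{a\,x_1\cdots x_m=b\,y\cdot\theta(y)\cdots\theta^{m-1}(y)\big\}\subset\PP^{m-1}\times\PP^m
$$
is a rational variety, on which $\theta$ acts. This gives an element of order $m$ in $\Bir(\PP^{2m-2})$.
Together with any transformation that is not one of its powers, it generates an infinite non-abelian group.
We do not claim that the bound in Theorem~\ref{theorem:main} is sharp.
For a given prime $p$, what is the smallest $n$ such that $\Bir(\PP^n)$ has a maximal algebraic subgroup of order $p$?
\end{example}

\end{document}
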